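\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Speh}{\operatorname{Speh}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\dist}{\operatorname{-dist}}
\newcommand{\type}{\operatorname{-type}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\bs}{\backslash}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\hhh}{\mathfrak{h}}
\newcommand{\PP}{\mathfrak{P}}
\newcommand{\IE}{\mathfrak{IE}}
\newcommand{\sing}{\mathfrak{S}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert#1\rVert}

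\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The discrete distinguished spectrum]{The discrete distinguished spectrum of
$\Sp_{2n}$ with respect to $\Sp_n\times\Sp_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}

\begin{abstract}
Lapid and Offen defined the distinguished automorphic spectrum of a pair $(G,H)$ and bounded it
from above and from below for $(\Sp_{2n},\Sp_n\times\Sp_n)$. Among the Arthur parameters whose
central Rankin--Selberg values are non-zero, we determine those which occur in its discrete part:
they are exactly the ones allowed by the upper bound. We also show that the upper bound itself is
strict for every $n\ge3$. On the way we obtain a Langlands decomposition of the distinguished
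spectrum for every symmetric pair with $G$ semisimple.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a connected semisimple group over a number field $F$ and let $H$ be the group of fixed
points of an involution of $G$. Write $[G]=G(F)\bs G(\A)$. The integral over $H(F)\bs H(\A)$ of a
square-integrable automorphic form often diverges, while that of a pseudo Eisenstein series
converges. Lapid and Offen \cite{LO} therefore define the \emph{distinguished spectrum}
$L^2_{H\dist}([G])$ as the space of vectors orthogonal to every pseudo Eisenstein series all of
whose right translates have zero period. Its discrete part is denoted by $L^2_{\disc,H\dist}([G])$.

Their main results concern $(G,H)=(\Sp_{2n},\Sp_n\times\Sp_n)$, where $\Sp_n$ has rank $n$.
They bound the distinguished spectrum from above by a condition on cuspidal supports
\cite[Theorem 8.4]{LO}. For the discrete part the bound reads
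\begin{equation}\label{eq: upper}
L^2_{\disc,H\dist}([G])\subseteq L^2_{\disc,H\type}([G]).
\end{equation}
(The right-hand side is recalled in \S\ref{sec: pair}.) They expected this inclusion to be proper,
but left that open. As a lower bound they exhibit one family of residual representations
\cite[Theorem 8.11]{LO}. Our purpose is to find out how much of the gap between the two bounds is
filled by the distinguished spectrum.

By a \emph{parameter} we mean a formal sum $\psi=\tau_1[a_1]\boxplus\dots\boxplus\tau_r[a_r]$.
Here $\tau_i$ is a self-dual cuspidal representation of $\GL_{d_i}(\A)$, the pairs $(\tau_i,a_i)$
are distinct, $\sum d_ia_i=4n+1$, and the positive integer $a_i$ is even if $\tau_i$ is symplectic
and odd if $\tau_i$ is orthogonal. A representation of $G(\A)$ has parameter $\psi$ if almost all
of its Satake parameters are those of the isobaric sum of the $\tau_i|\det|^j$,
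$j=\frac{1-a_i}2,\dots,\frac{a_i-1}2$. According to Arthur \cite{A2} every discrete automorphic
representation has a parameter, but our proofs make no use of this. Consider the following
condition on completed $L$-functions:
\begin{equation}\label{eq: nonvan}
L(\tfrac12,\tau_i\times\tau_j)\ne0\quad\text{whenever }a_i\not\equiv a_j\pmod2.
\end{equation}
Our main result (Theorem \ref{thm: main}) is that, under \eqref{eq: nonvan}, \emph{the parameter
$\psi$ occurs on the left-hand side of \eqref{eq: upper} if and only if it occurs on the
right-hand side, and that this happens if and only if for every orthogonal $\tau$}
\begin{equation}\label{eq: balanced}
\sum_{i:\,\tau_i=\tau}(-1)^{(a_i-1)/2}=
\begin{cases}1&\text{if $\tau$ is the trivial character $\one$ of $\GL_1(\A)$,}\\
0&\text{otherwise.}\end{cases}
\end{equation}
The lower bound of \cite{LO} is the case
$\psi=\tau_1[2]\boxplus\dots\boxplus\tau_k[2]\boxplus\one[1]$. Condition \eqref{eq: nonvan} is
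empty when no $\tau_i$ is symplectic, and in particular for the spectrum supported on the Borel
subgroup.

Nevertheless, \emph{the inclusion \eqref{eq: upper} is strict for every $n\ge3$ and every $F$}
(Theorem \ref{thm: strict}). Indeed, two residual representations with the same parameter may be
one distinguished and the other not. We stop short of a complete description of
$L^2_{\disc,H\dist}([G])$; see Remark \ref{rem: open}.

The proof of the main result rests on the compatibility of distinction with parabolic induction.
We establish it for all symmetric pairs, in the form of a decomposition of $L^2_{H\dist}([G])$ in
terms of the discrete distinguished spectra of Levi subgroups (Theorem \ref{thm: decomposition}).
The existence of such a decomposition is raised as a question in the introduction of \cite{LO}.
For the symplectic pair it is \cite[Conjecture 8.5]{LO} (see Remark \ref{rem: conjecture}).

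Let us mention the earlier work closest to ours. The representations in the lower bound of
\cite{LO} are due to Ginzburg--Rallis--Soudry \cite{GRS1,GRS2}. Regularized periods of related
residual representations are studied by Friedberg--Ginzburg--Offen \cite{FGO}, and Wang--Xin
\cite{WX} carry the analysis of \cite{LO} over to unitary groups. The decomposition in
Theorem \ref{thm: decomposition} is a global counterpart of the one by boundary degenerations in
\cite{SV}. Its proof combines the orbit analysis of \cite{LR,LO} with multipliers and with the
limit argument familiar from the Langlands classification. The residual spectrum of classical
groups, including the role of \eqref{eq: nonvan}, was investigated by M\oe glin \cite{M1,M2}; see
also \cite{JLZ}. We need to realize residual representations as \emph{values} of a holomorphic
family, so that we may approach them along a subspace of our choice. For the spherical Borel
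Eisenstein series this was done by Hegde \cite{He}, following Kazhdan--Okounkov \cite{KO}, and we
adapt their Euler class argument to ramified cuspidal data.

The paper is arranged as follows. After the preliminaries of \S\ref{sec: notation} we treat general
symmetric pairs in \S\ref{sec: symmetric}. In \S\ref{sec: residual} we construct the residual
representations. The two theorems on the discrete spectrum are proved in \S\ref{sec: main}.

\section{Notation and preliminaries}\label{sec: notation}

\subsection{Pseudo Eisenstein series}
Fix a maximal split torus $T$ of $G$, with Weyl group $W$, and a maximal compact subgroup $K$ of
$G(\A)$ in good position. Parabolic and Levi subgroups are defined over $F$ and contain $T$.
The symbols $T_M$, $A_M$, $\aaa_M$, $W^M$, $H_P$, $\delta_P$ and $\norm g$ are as in
\cite[\S2]{LO}, and $[M]=M(F)\bs M(\A)^1$. The opposite of $Q=LV$ is $\bar Q=L\bar V$.
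For $P=MU$ and a space $\pi$ of automorphic forms on $[M]$, let $I_P(\pi)$ be the $K$-finite part
of the normalized induced space. For $\varphi\in I_P(\pi)$ we have the section
$\varphi_\lambda=e^{\langle\lambda,H_P\rangle}\varphi$, the Eisenstein series $E(\varphi,\lambda)$
and the intertwining operators $M_{P'|P}(w,\lambda)$. We write $I_P(\pi,\lambda)$ for the
corresponding representation.

Let $\pi$ be an isotypic component of the cuspidal spectrum of $M$. Denote by $P^R(P,\pi)$ the
space of rapidly decreasing holomorphic functions $\lambda\mapsto\phi[\lambda]$ on the tube
$\norm{\Re\lambda}<R$ with values in a finite-dimensional subspace of $I_P(\pi)$. We identify
$\phi$ with the function $\int_{i\aaa_M^*}\phi[\lambda]_\lambda\,d\lambda$ on $G(\A)$. For
$Q=LV\supseteq P$ put
\[
\theta^Q_\phi(g)=\sum_{\gamma\in P(F)\bs Q(F)}\phi(\gamma g),\qquad\theta_\phi=\theta^G_\phi.
\]
Given $N$, if $R$ is large then $\sum_\gamma|\phi(\gamma lk)|\ll\norm l^{-N}$ for $k\in K$ and $l$
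in a Siegel set of $L(\A)$ (cf.~\cite[Lemma 2.3]{LO}). As in \cite{LO}, we fix $R$ larger than a
bound depending only on $(G,H)$. All our results hold for every such $R$. Let $\PP_G$ be the span
of the $\theta_\phi$, and let $\PP_L$ be the analogous space on $[L]$.

We write the Langlands decomposition as
\[
L^2([G])=\bigoplus_{[L]}\IE_L\bigl(L^2(i\aaa_L^*;\Ind L^2_{\disc}([L]))^{N_G(L)}\bigr).
\]
The sum is over associate classes, the superscript refers to the functional equations
$\varphi(w\lambda)=M(w,\lambda)\varphi(\lambda)$, and $\IE_L(\varphi)$ is the integral of
$E(\varphi(\lambda),\lambda)$.

\subsection{Multipliers}
Here and in \S\ref{sec: symmetric} we assume that $F=\Q$, as we may by restriction of scalars.
Let $\hhh$ be the real span of the cocharacters of a maximal torus containing $T$, and let $W_\C$
and $W^L_\C$ be the absolute Weyl groups of $G$ and $L$. Using the Killing form we identify
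$\aaa_M^*=\aaa_M\subseteq\hhh=\hhh^*$. Recall that two points of $\aaa_T$ which are conjugate
under $W_\C$ are conjugate under $W$. We represent the infinitesimal character of $\pi$ by a
vector $\chi_\pi\in\hhh_\C$ orthogonal to $\aaa_M$.

Let $\OO_L$ be the algebra of $W^L_\C$-invariant entire functions on $\hhh_\C$ of polynomial
growth in every vertical tube. If $M\subseteq L$, it acts on $P^R(P,\pi)$ by
$(z\phi)[\lambda]=z(\chi_\pi+\lambda)\phi[\lambda]$. The polynomials in $\OO_L$ form the center
$\mathfrak z_L$ of the enveloping algebra of $L$. We call $z\in\OO_L$ \emph{transverse} if it does
not vanish identically on any translate of $\aaa_{L,\C}$. Products of transverse elements are
transverse. We will often use the following observation.
\begin{equation}\label{eq: transverse}
\parbox{0.85\textwidth}{If an affine subspace of $\hhh_\C$ is not stable under translation by
$\aaa_L$, then some transverse polynomial vanishes on it to any prescribed order.}
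\end{equation}
To see it, take a power of $\prod_{u\in W^L_\C}\ell\circ u$, where $\ell$ is an affine function
which vanishes on the subspace and is not constant along $\aaa_L$.

Let $\phi\in P^R(P,\pi)$ and let $Q=LV$ be any parabolic subgroup. Let $w$ run over representatives
of the cosets $W^Lw$ with $wMw^{-1}\subseteq L$. Put $P_w=(wPw^{-1}\cap L)V$ and define a
meromorphic section by
\[
\phi_{Q,w}[w\lambda]=M_{P_w|P}(w,\lambda)\phi[\lambda].
\]

\begin{lemma}\label{lem: trace}
There is a transverse $z_1\in\OO_L$ with the following property. For all $z\in z_1\OO_L$ the
sections $z\phi_{Q,w}$ and $z\phi_{\bar Q,w}$ belong to the spaces $P^R$, and the functions
$\Psi_Q=\sum_w\theta^Q_{z\phi_{Q,w}}$ and $\Psi_{\bar Q}=\sum_w\theta^{\bar Q}_{z\phi_{\bar Q,w}}$
satisfy:
\begin{enumerate}
\item $\sum_{\gamma\in\bar Q(\Q)\bs G(\Q)}\Psi_{\bar Q}(\gamma g)=\theta_{\tilde z\phi}(g)$, where
$\tilde z=\sum_{u\in W^L_\C\bs W_\C}z\circ u\in\OO_G$.
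\item $\int_{V(\A)}\Psi_{\bar Q}(vg)\,dv=\Psi_Q(g)$.
\item If $\delta\subseteq L^2_{\disc}([L])$ is irreducible and $\varphi\in I_Q(\delta)$, then
\[
\int_{V(\A)L(\Q)\bs G(\A)}\Psi_Q\,\varphi_\lambda=
z(-\chi_\delta-\lambda)\int_{[G]}\theta_\phi\,E(\varphi,\lambda)
\]
as meromorphic functions on a tube whose radius tends to infinity with $R$.
\end{enumerate}
\end{lemma}

\begin{proof}
The groups $wPw^{-1}$ and $P_w$ have the same intersection with $L$. Hence $M_{P_w|P}(w,\lambda)$
is a product of rank one operators $M(s)$ attached to roots which are non-trivial on $\aaa_L$.
By M\"uller \cite{Mu}, the matrix coefficients of $M(s)$ are meromorphic of finite order.
Multiplying a common denominator by $\exp(s^{4j+2})$, $j\gg0$, we obtain an entire $q\ne0$ such
that $q$ and $qM$ (on the given $K$-types) are entire and bounded in vertical strips. The variable
$s$ is the restriction to $\chi_{w\pi}+w\aaa_{M,\C}$ of a function $\ell=c\alpha+c'$, where
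$c\in\R^*$ and $\alpha$ is an absolute root which is non-trivial on $\aaa_L$. Thus
$\prod_{u\in W^L_\C}q\circ\ell\circ u$ is transverse. Let $z_1$ be the product of these functions,
for all the rank one operators that occur for $Q$ or $\bar Q$, times a transverse polynomial
vanishing on each $u(\chi_\pi+\aaa_{M,\C})$, $u\in W_\C$, with $u\aaa_M\not\supseteq\aaa_L$.

Two elements of the spaces $P^R$ which are related by an intertwining operator define the same
pseudo Eisenstein series. This follows from the inner product formula \cite[II.2.1]{MW2} and the
functional equations. So the left-hand side of (1) is the pseudo Eisenstein series of
$\sum_wz(\chi_{w\pi}+w\lambda)\phi[\lambda]$. On the other hand, only the cosets with
$u^{-1}\aaa_L\subseteq\aaa_M$ contribute to $\tilde z(\chi_\pi+\lambda)$. Such a coset is
determined by the image under $u^{-1}$ of a generic point of $\aaa_L$, and this image is
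$W$-conjugate to that point. These cosets therefore correspond bijectively to the $w$'s, and (1)
follows.

For (2), shift the contours deep into the chamber of $\bar Q$, where integration over $V(\A)$ is
an intertwining operator, apply the functional equation, and shift back.

For (3), take $\Re\lambda$ deep in the chamber of $Q$ and unfold the Eisenstein series. The
constant term of $\theta_\phi$ along $Q$ is $\sum_w\theta^Q_{\phi_{Q,w}}$, provided that
$\phi_{Q,w}$ is integrated over the contour through $-\Re\lambda$, where its intertwining integral
converges. The pairing of $\theta^Q_{\phi_{Q,w}}$ with $\varphi_\lambda$ depends only on finitely
many jets of $\phi_{Q,w}$. Replacing $\phi_{Q,w}$ by $z\phi_{Q,w}$ multiplies it by
$z(-\chi_\delta-\lambda)$ if $z\in\mathfrak z_L$, and hence for all $z\in\OO_L$. The identity
extends by analytic continuation.
\end{proof}

\section{The distinguished spectrum of a symmetric pair}\label{sec: symmetric}

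\subsection{}
Let $H$ be the fixed point group of an arbitrary involution $\vartheta$ of $G$. Put
$Y=H(\A)\bs G(\A)$ and $X=H(\Q)\bs G(\Q)\subseteq Y$. To $y=Hg$ we attach the involution
$\vartheta_y=\Ad(g)^{-1}\vartheta\Ad(g)$, and a subscript $y$ denotes a stabilizer. For a Levi
subgroup $L$ and $\Phi\in C_c(Y)$ let
\[
X_L=\{x\in X:\vartheta_x(t)=t^{-1}\text{ for all }t\in T_L\},\qquad
\Theta^L_\Phi(l)=\sum_{x\in X_L}\Phi(xl),\quad l\in L(\A).
\]
Since $H\bs G$ is affine, $\Theta^L_\Phi$ has moderate growth, with an exponent independent of
$\Phi$. Define
\[
\PP_L^\circ=\Bigl\{f\in\PP_L:\int_{[L]}f\,\Theta^L_\Phi=0\text{ for all }\Phi\Bigr\},\qquad
L^2_{\disc,X\dist}([L])=L^2_{\disc}([L])\cap(\PP_L^\circ)^\perp.
\]
The space $\PP_L^\circ$ is stable under complex conjugation, under $\mathfrak z_L$ and under the
Hecke algebra. If $X_L$ is empty then $L^2_{\disc,X\dist}([L])=0$. If $X_L$ is a single orbit
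$xL(\Q)$, then $\PP_L^\circ$ consists of the $f$ all of whose translates have zero period over
$L_x$, and we recover the discrete $L_x$-distinguished spectrum of $L$. In particular,
$L^2_{H\dist}([G])=(\PP_G^\circ)^\perp$.

\begin{lemma}\label{lem: multiplier}
If $\sum_i\theta_{\phi_i}\in\PP_G^\circ$ and $z\in\OO_G$, then
$\sum_i\theta_{z\phi_i}\in\PP_G^\circ$.
\end{lemma}

\begin{proof}
Suppose first that $z(\nu)=\sum_{u\in W_\C}e^{\langle u\nu,Z\rangle}$ with $Z\in\hhh$. By Arthur's
multiplier theorem \cite[Theorem III.4.2]{A1}, for every bi-$K_\infty$-finite
$\beta\in C_c^\infty(G(\R))$ there is another such function $\beta'$ for which
$I_P(\beta',\lambda)=z(\chi_\pi+\lambda)I_P(\beta,\lambda)$ for all $\pi$ and $\lambda$. Letting
$\beta$ approximate the identity on the relevant $K$-types, we obtain the assertion in this case.
In general, $z(\nu)e^{\epsilon\langle\nu,\nu\rangle}$ is an integral of such functions against a
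density in $Z$ which decays faster than any exponential. Since the period of $\theta_\phi$ is
continuous in $\phi$, we may integrate over $Z$ and then let $\epsilon\to0$.
\end{proof}

\subsection{}
Fix $Q=LV$. The map $X_L\times V(\Q)\to X$ is injective, because
$\vartheta_{xv}(Q)=v^{-1}\bar Qv$ for $x\in X_L$. Put
\[
\xi_\Phi(g)=\sum_{x\in X_L}\int_{V(\A)}\Phi(xvg)\,dv,\qquad
B(\Psi,\Phi)=\int_{V(\A)L(\Q)\bs G(\A)}\Psi\,\xi_\Phi.
\]
The function $\xi_\Phi$ is continuous and is majorized by the constant term of
$\Theta^G_{|\Phi|}$.

\begin{lemma}\label{lem: orbits}
Let $P\subseteq Q$ and let $\pi$ be cuspidal. There is a transverse polynomial $z_0$ such that
$\int_{[G]}\theta_\phi\,\Theta^G_\Phi=B(\theta^Q_\phi,\Phi)$ for all $\phi\in z_0P^R(P,\pi)$ and
all $\Phi$.
\end{lemma}

\begin{proof}
Unfolding gives the absolutely convergent expression
\[
\int_{[G]}\theta_\phi\,\Theta^G_\Phi=
\sum_{x\in X/P(\Q)}\int_{P_x(\Q)\bs G(\A)}\phi(g)\Phi(xg)\,dg.
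\]
The orbits contained in $X_LV(\Q)$ add up to $B(\theta^Q_\phi,\Phi)$. Consider any other orbit.
By \cite[Lemma 2.4]{HW}, $P$ contains a $\vartheta_x$-stable maximal split torus, so we may choose
$x$ with $\vartheta_xT=T$.

Suppose that $\vartheta_xM\ne M$. Then $M\cap\vartheta_xU$ is the unipotent radical of a proper
parabolic subgroup of $M$. The fixed points of $\vartheta_x$ in the unipotent radical of
$P\cap\vartheta_xP$ form a normal subgroup of $P_x$. This subgroup projects onto
$M\cap\vartheta_xU$, as one sees from the map $Z\mapsto Z+\vartheta_xZ$ on Lie algebras. The
contribution of $x$ thus vanishes by cuspidality.

Suppose that $\vartheta_xM=M$, and let $\aaa_M^\pm$ be the eigenspaces of $\vartheta_x$ in
$\aaa_M$. Then $P_x=M_xU_x$, and the contribution of $x$ factors through
$\int_{\aaa_M^+}\phi(e^Zg)\delta_{P_x}(e^Z)^{-1}\,dZ$. It therefore depends only on the restriction
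of $\phi[\cdot]$ to a certain translate of $\aaa^-_{M,\C}$. Only finitely many such subspaces
occur, since $\vartheta_x$ permutes the roots and $\delta_{P_x}$ is given by a partial sum of the
roots in $U$. None of them is stable under $\aaa_L$, because $x\notin X_L$. Now apply
\eqref{eq: transverse}.
\end{proof}

The next lemma is a version of Langlands's lemma on the asymptotics of matrix coefficients.

\begin{lemma}\label{lem: limit}
Let $\Psi$ be a finite sum of functions $\theta^Q_\phi$, and put
$\bar\Psi(g)=\int_{\bar V(\A)}\Psi(\bar vg)\,d\bar v$. Suppose that $B(\Psi(a\,\cdot),\Phi)=0$ for
all $a\in A_L$ and all $\Phi$. Then $\int_{[L]}\bar\Psi(lak)\Theta^L_\Phi(l)\,dl=0$ for all
$a\in A_L$, $k\in K$ and all $\Phi$.
\end{lemma}

\begin{proof}
The hypothesis is invariant under right translation of $\Psi$, so we may take $k=1$. It suffices
to consider $\Phi\ge0$ of the form $\Phi_S\otimes1^S$. Here $S\ni\infty$ is a finite set of places
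and $1^S=\otimes_{p\notin S}1_p$, where $1_p$ is the characteristic function of the image of $K_p$.

We begin with two estimates. Let $Q'\supseteq Q$ be a maximal parabolic subgroup and $(u_i)$ a
basis of the Lie algebra of its unipotent radical. Let $b(y)$ be the determinant of the matrix of
Killing products of $\vartheta_yu_i$ and $u_j$. Then $b(x)\in\Q^*$ for $x\in X_L$, and
\begin{equation}\label{eq: height}
|b(xq)|=\delta_{Q'}(q)^2,\qquad x\in X_L,\ q\in Q(\A).
\end{equation}
Hence $\delta_{Q'}(l)\ll1$ for all $Q'$ whenever $\xi_\Phi(lk)\ne0$. Let $\norm l_1$ be the height
of the image of $l$ in $[L]$ and put $\omega(l)=\delta_Q(l)^t\norm l_1^{-N}$, where $t\gg N\gg0$.
It follows that
\begin{equation}\label{eq: omega}
\sup_{k\in K}\int_{L(\Q)\bs L(\A)}\omega(l)\xi_\Phi(lk)\delta_Q(l)^{-1}\,dl<\infty.
\end{equation}
Since $R$ is large, we also have $\Psi(lk)\ll\omega(l)$.

Next, let $a\in T_L(\Q_S)$ satisfy $|\alpha(a)|_p\ge1$ for all $p\in S$ and all roots $\alpha$ in
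$V$. For $\bar v\in\bar V(\Q_S)$ write $\bar v\in V(\A)l_1K$ and $a\bar va^{-1}\in V(\A)l_2K$, and
put $m=l_2^{-1}l_1$. Let $\mathcal E$ be a rational representation of $G$ and let
$u\in\mathcal E^V$ be a weight vector for $T_L$. At each place of $S$,
\[
\norm{l_2^{-1}u}\asymp\norm{a\bar v^{-1}a^{-1}u}\ll\norm{\bar v^{-1}u}\asymp\norm{l_1^{-1}u}.
\]
So $m$ acts on $\mathcal E^V$ with bounded norm, and in particular $\delta_{Q'}(m)\ll1$ for all
$Q'$. Since $G/V$ is quasi-affine, we can choose $\mathcal E$ such that $L$ acts faithfully on
$\mathcal E^V$. Cramer's rule then gives $\norm m\ll\delta_Q(m)^{-c}$, with $c$ depending only on
$G$. By \eqref{eq: omega}, uniformly in $a$,
\begin{equation}\label{eq: dominate}
\int_{L(\Q)\bs L(\A)}|\Psi(l\bar v)|\,\xi_\Phi(la\bar va^{-1})\delta_Q(l)^{-1}\,dl
\ll\delta_Q(l_2)\delta_Q(m)^t\norm m^N\ll\delta_Q(l_1).
\end{equation}
The right-hand side is integrable over $\bar V(\Q_S)$. The same argument, with $1$ in place of
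$a\bar va^{-1}$, gives $\norm{l_1}\ll\delta_Q(l_1)^{-c}$ for all $\bar v\in\bar V(\A)$, whence
\begin{equation}\label{eq: dominate2}
\int_{\bar V(\A)}|\Psi(l\bar v)|\,d\bar v\ll\omega(l).
\end{equation}

Enlarge $S$ so that $\Psi$ is right $K^S$-invariant. Choose a sequence $a_j\in T_L(\Q_S)$, lying in
$T_L(\Q)A_L(T_L(\A)\cap K^S)$, such that $|\alpha(a_j)|_p\to\infty$ for all $p\in S$ and all roots
$\alpha$ in $V$. The function $\Psi(a_j^{-1}\cdot)$ is a left translate of $\Psi$ by an element of
$A_L$, so $B(\Psi(a_j^{-1}\cdot a_j),\Phi)=0$. Integrating over the big cell at $S$ and changing
variables, we get
\[
\int_{\bar V(\Q_S)}\int_{L(\Q)\bs L(\A)}
\Psi(l\bar v)\,\xi_\Phi(la_j\bar va_j^{-1})\delta_Q(l)^{-1}\,dl\,d\bar v=0.
\]
Let $j\to\infty$, using \eqref{eq: dominate}, and then let $S$ increase, using
\eqref{eq: dominate2}. The result is
\begin{equation}\label{eq: radon}
\int_{L(\Q)\bs L(\A)}\bar\Psi(l)\delta_Q(l)\sum_{x\in X_L}\int_{V(\A)}\Phi(xlv)\,dv\,dl=0.
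\end{equation}

It remains to remove the integral over $V(\A)$. Let $Y_S=H(\Q_S)\bs G(\Q_S)$ and let $Y'_S$ be the
closed subset where $\vartheta_yQ=\bar Q$. The map $Y'_S\times V(\Q_S)\to Y_S$ is an open
embedding. Define $\Phi'_S(yv)=\Phi_S(y)\beta(v)$ on its image, where $\beta\ge0$ is compactly
supported with integral $1$, and apply \eqref{eq: radon} to $\Phi'_S\otimes1^S$. For $y=xl$ the
integral over $V(\A)$ becomes
\[
\Phi_S(y)\prod_{p\notin S}\int_{V(\Q_p)}1_p(yv)\,dv.
\]
The $p$-th factor is at least $1_p(y)$, so this expression decreases to $\Phi(y)$ as $S$ grows.
By dominated convergence,
$\int_{L(\Q)\bs L(\A)}\bar\Psi\,\delta_Q\,\Theta^L_\Phi=0$. This says that a Radon measure on $Y$
vanishes, so it remains true for bounded Borel functions $\Phi$ of compact support. By
\eqref{eq: height}, $H_Q(l)$ is a Borel function of $xl$. We may therefore insert any test function
of $H_Q(l)$ in the integral, and the lemma follows.
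\end{proof}

\subsection{}
We can now compare $G$ with its Levi subgroups.

\begin{proposition}\label{prop: induction}
Let $\delta\subseteq L^2_{\disc,X\dist}([L])$ be irreducible and let $\varphi\in I_Q(\delta)$. Then
$\int_{[G]}f\,E(\varphi,\lambda)$ vanishes identically in $\lambda$ for every $f\in\PP_G^\circ$.
\end{proposition}

\begin{proof}
Write $f=\sum_i\theta_{\phi_i}$. Let $z$ be the product of the elements $z_1$ attached to the
$\phi_i$ by Lemma \ref{lem: trace} and of the polynomials $z_0$ of Lemma \ref{lem: orbits} for
$\bar Q$ and the cuspidal data of the sections $(\phi_i)_{\bar Q,w}$. Let $\Psi_Q$ and
$\Psi_{\bar Q}$ be the sums over $i$ of the functions of Lemma \ref{lem: trace}. By part (1) of
that lemma and Lemma \ref{lem: multiplier}, the sum of $\Psi_{\bar Q}$ over $\bar Q(\Q)\bs G(\Q)$
lies in $\PP_G^\circ$. The same holds for the left translates of $\Psi_{\bar Q}$ by $A_L$, since
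translation amounts to multiplying $z$ by an exponential. By Lemma \ref{lem: orbits},
$\Psi_{\bar Q}$ satisfies the hypothesis of Lemma \ref{lem: limit} for $\bar Q$. In view of
Lemma \ref{lem: trace}(2), the conclusion is that $\Psi_Q(\cdot\,ak)\in\PP_L^\circ$ for all $a$
and $k$. Hence the left-hand side of Lemma \ref{lem: trace}(3) is zero. As $z$ is transverse, the
proposition follows.
\end{proof}

\begin{theorem}\label{thm: decomposition}
For every symmetric pair $(G,H)$ with $G$ connected and semisimple,
\[
L^2_{H\dist}([G])=
\bigoplus_{[L]}\IE_L\bigl(L^2(i\aaa_L^*;\Ind L^2_{\disc,X\dist}([L]))^{N_G(L)}\bigr).
\]
\end{theorem}

\begin{proof}
The inclusion $\supseteq$ follows from Proposition \ref{prop: induction}.

The spectral measure of $\mathfrak z_G$ on the image of $\IE_L$ is absolutely continuous on
countably many translates of $i\aaa_L$, modulo $W_\C$. For non-associate $L$'s these measures are
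mutually singular. Hence every closed invariant subspace of $L^2([G])$ is the sum of its
intersections with the images of the $\IE_L$. So let $\IE_L(\varphi)\in L^2_{H\dist}([G])$. By
separability it suffices to show that $(\Psi_1,\varphi(\lambda))=0$ for almost all $\lambda$,
whenever $\Psi_1$ is a $K$-finite vector induced from $\PP_L^\circ$. For given cuspidal data and
$K$-types only finitely many discrete representations of $L$ are involved
\cite[VI.1.8]{MW2}. Applying an element of $\mathfrak z_L$, we may assume that the discrete part of
$\Psi_1$ has a single infinitesimal character $\chi$.

For $h\in C_c^\infty(\aaa_L)$ write $\Psi=h(H_Q(\cdot))\Psi_1=\sum_i\theta^Q_{\phi_i}$. Let $z$ be
a transverse polynomial, independent of $h$, which is divisible by the relevant $z_0$'s. The
restrictions of $z\Psi$ to the cosets of $L(\A)^1$ in $L(\A)K$ lie in $\PP_L^\circ$, so
$B(z\Psi,\Phi)=0$. Thus $f=\sum_i\theta_{z\phi_i}\in\PP_G^\circ$ by Lemma \ref{lem: orbits}.

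The cuspidal exponents of $E(\varphi(\lambda),\lambda)$ are of the form $w(\mu+\lambda)$, and only
finitely many $\mu$ matter for the pairing with $f$. By \eqref{eq: transverse} we may choose $z$ so
that the terms with $w\aaa_L\ne\aaa_L$ do not contribute. Then
\[
(f,E(\varphi(\lambda),\lambda))=
\sum_{w\in N_G(L)/L}\bigl(z\Psi,(M(w,\lambda)\varphi(\lambda))_{w\lambda}\bigr).
\]
Integrating over $\lambda$ and using the functional equations of $\varphi$, we obtain
\[
\int_{i\aaa_L^*}\hat h(\lambda)z(\chi+\lambda)(\Psi_1,\varphi(\lambda))\,d\lambda=0,
\]
where $\hat h$ is the Fourier transform. Since $h$ is arbitrary and $z$ is transverse, we are done.
\end{proof}

\section{Residual representations}\label{sec: residual}

\subsection{}\label{sec: datum}
From now on $G=\Sp_{2n}$, over any number field $F$. In this section $\psi$ is a parameter
satisfying \eqref{eq: nonvan} and \eqref{eq: balanced}. Let $S_a$ be the irreducible
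$a$-dimensional representation of $\mathfrak{sl}_2$, and put
$V_\tau=\bigoplus_{i:\tau_i=\tau}S_{a_i}$. This is an orthogonal or a symplectic space, according
to the type of $\tau$. By \eqref{eq: balanced} its dimension is odd exactly when $\tau=\one$.
Let $\check G$ be the product of the connected isometry groups of the $V_\tau$. Let $e$ and $h$ be
the images in its Lie algebra of the standard raising and semisimple elements of $\mathfrak{sl}_2$.

Write $h/2=\lambda^0=(\lambda^0_1,\dots,\lambda^0_k)$ in the usual coordinates on a Cartan
subalgebra, arranged so that $\lambda^0_1\ge\dots\ge\lambda^0_k\ge0$. Put $\pi_j=\tau$ if the
$j$-th coordinate belongs to $V_\tau$. Then $\pi=\pi_1\otimes\dots\otimes\pi_k$ is a cuspidal
representation of the Levi part $M$ of a standard parabolic subgroup $P$ of $G$. We identify
$\aaa_M^*$ with $\R^k$ through the characters $|\det|^{\lambda_j}$. The intertwining operators
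$M(w,\lambda)$ between standard parabolic subgroups are indexed by signed permutations.

The set $\Sigma$ of roots of $\check G$ consists of the linear forms
\[
\pm\lambda_i\pm\lambda_j\ \ (\pi_i=\pi_j,\ i\ne j),\qquad
\pm2\lambda_j\ \ (\pi_j\text{ symplectic}),\qquad\pm\lambda_j\ \ (\pi_j=\one).
\]
They are proportional to coroots of $T_M$, which gives a meaning to the condition $w\alpha>0$. Let
$\Sigma_j=\{\alpha\in\Sigma:\alpha(\lambda^0)=j\}$, let $W_0$ be the Weyl group of $\Sigma_0$, and
put
\[
D(\lambda)=\prod_{\alpha\in\Sigma_1}(\alpha(\lambda)-1),\qquad
\Delta(\lambda)=\prod_{\alpha\in\Sigma_0,\,\alpha>0}\alpha(\lambda),\qquad
E^*(\varphi,\lambda)=\frac{D(\lambda)}{\Delta(\lambda)}E(\varphi,\lambda).
\]
Let $w_1$ be the shortest signed permutation with $w_1\lambda^0=-\lambda^0$.

\begin{lemma}\label{lem: operators}
\begin{enumerate}
\item For every $w$, the operator
$\prod_{\alpha\in\Sigma_1,\,w\alpha<0}(\alpha(\lambda)-1)\cdot M(w,\lambda)$ is holomorphic near
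$\lambda^0$.
\item For $\alpha\in\Sigma_0$ we have $M(s_\alpha,\lambda)=-1$ on the hyperplane
$\alpha(\lambda)=0$.
\item The operator $M_*=\lim_{\lambda\to\lambda^0}D(\lambda)M(w_1,\lambda)$ is non-zero on every
non-zero direct summand of $I_P(\pi,\lambda^0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The rank one factors of $M(w,\lambda)$ are of linear type, with variable
$s=\lambda_i\pm\lambda_j$, or of Siegel type, with variable $s=\lambda_j$. At $\lambda^0$ we have
$s\in\frac12\Z_{\ge0}$. At $s=0$ the factors are holomorphic and unitary. In general, up to
$\epsilon$-factors, they are the normalized operators of \cite{Sh2} multiplied by
\[
\frac{L(s,\pi_i\times\pi_j)}{L(s+1,\pi_i\times\pi_j)}\qquad\text{or}\qquad
\frac{L(s,\pi_j)L(2s,\pi_j,\wedge^2)}{L(s+1,\pi_j)L(2s+1,\pi_j,\wedge^2)}.
\]
When $s>0$ at $\lambda^0$, this quotient has a simple pole if $s$ is proportional to an element of
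$\Sigma_1$, and otherwise it is finite and non-zero. Here we use \cite{JS,Sh1} at the points
$\ge1$. At $\frac12$ we use \eqref{eq: nonvan}, which includes $L(\frac12,\pi_j)\ne0$ for
symplectic $\pi_j$ because $\one$ occurs in $\psi$.

At a place $v$, the representation $\pi_v$ is induced from a discrete series twisted by a real
vector $\varepsilon$ with entries in $(-\frac12,\frac12)$. For discrete series data and real $s$,
the normalized rank one operators have the following properties (\cite[I.6.3]{MW1},
\cite[\S4]{Ki}). For $s>0$ they are non-zero multiples of the convergent intertwining integrals.
They are holomorphic and invertible for $|s|<1$ in the linear case and for $|s|<\frac12$ in the
Siegel case. Decomposing the normalized operators into these, we obtain (1).

A root which is $\ge0$ on $\lambda^0$ and $\le0$ on $\lambda^0+\varepsilon$ gives an operator in
the invertible range. Hence, up to isomorphisms of its source and target, the normalized operator
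$N_v(w_1,\lambda^0)$ is the long intertwining operator for a parabolic subgroup with respect to
which $\lambda^0+\varepsilon$ is dominant. The source of the latter is a direct sum of standard
modules, and by the Langlands classification its kernel is the radical. The same is then true of
$\otimes_{v\in S}N_v(w_1,\lambda^0)$ for finite $S$. The radical of a module of finite length
contains no non-zero direct summand. As $M_*$ is a non-zero multiple of
$\otimes_vN_v(w_1,\lambda^0)$, we get (3) by passing to $K^S$-fixed vectors for large $S$.

By conjugation, (2) reduces to the identity $M(0)=-1$ for $\tau\otimes\tau$ on a general linear
group \cite[Proposition 6.3]{KS} and for the trivial character on $\SL_2$.
\end{proof}

\subsection{}
By part (1) of the lemma and \cite[I.4.10]{MW2}, $D(\lambda)E(\varphi,\lambda)$ is holomorphic near
$\lambda^0$. By part (2) and the functional equation it vanishes wherever $\Delta$ does. Thus
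$E^*$ is holomorphic near $\lambda^0$, and we may set
\[
\Pi_\psi=\{E^*(\varphi,\lambda^0):\varphi\in I_P(\pi)\}.
\]
This is a quotient of $I_P(\pi,\lambda^0)$, so its constituents have parameter $\psi$.

\begin{proposition}\label{prop: residual}
The space $\Pi_\psi$ is non-zero and consists of square-integrable forms.
\end{proposition}

\begin{proof}
We start with square-integrability, following \cite{KO,He}. Given $\varphi$, put
\[
\varphi(\lambda)=|W_0|^{-1}\sum_{u\in W_0}\sgn(u)M(u,u^{-1}\lambda)\varphi.
\]
This is holomorphic near $\lambda^0$, and it satisfies $\varphi(\lambda^0)=\varphi$ and
$M(u,\lambda)\varphi(\lambda)=\sgn(u)\varphi(u\lambda)$. A coset $wW_0$ therefore contributes to
the cuspidal constant terms of $E^*(\varphi(\lambda),\lambda)$ the expression
\begin{equation}\label{eq: coset}
\frac1{\Delta(\lambda)}\sum_{u\in W_0}\sgn(u)C_w(u\lambda),\qquad
C_w(\lambda)=D(\lambda)\bigl(M(w,\lambda)\varphi(\lambda)\bigr)_{w\lambda}.
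\end{equation}
By Lemma \ref{lem: operators}(1), $C_w$ is a holomorphic multiple of $p_w(\lambda-\lambda^0)$,
where $p_w=\prod_{\alpha\in\Sigma_1,\,w\alpha>0}\alpha$. Let $\mathcal J$ be the ideal generated by
the $W_0$-invariant polynomials without constant term. If $p_w\in\mathcal J$, then
\eqref{eq: coset} vanishes at $\lambda^0$.

Suppose that $p_w\notin\mathcal J$. Let $\check G_0$ be the centralizer of $h$ and let
$\mathfrak g_1\ni e$ be the sum of the root spaces of $\Sigma_1$. Let $\mathfrak b$ be the Borel
subalgebra with roots $\{\alpha\in\Sigma:w\alpha<0\}$, and $B_0$ the corresponding Borel subgroup
of $\check G_0$. The cohomology of $\check G_0/B_0$ is the polynomial ring modulo $\mathcal J$, and
$\pm p_w$ is the Euler class of the homogeneous bundle with fiber
$\mathfrak g_1/\mathfrak g_1\cap\mathfrak b$. So the section $g\mapsto\Ad(g)^{-1}e$ of this bundle
has a zero. After conjugating by $\check G_0$ we may assume that $e\in\mathfrak b$.

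For $1\le r\le k$ let $U_r\subseteq\bigoplus V_\tau$ be spanned by the vectors of weights
$-(w\lambda)_1,\dots,-(w\lambda)_r$. It is isotropic and stable under $e$ and $h$. On a subspace of
an $\mathfrak{sl}_2$-module which is stable under $e$ and $h$, the trace of $h$ is non-negative,
since $e^j$ embeds the $(-j)$-eigenspace in the $j$-eigenspace. If the trace is zero, then these
embeddings are bijective and the subspace is a submodule. But $V_\tau$ has no non-zero isotropic
submodule, as it is multiplicity free. If $\tau$ is a representation of $\GL_{d_\tau}$, we conclude
that $\sum_\tau d_\tau\operatorname{tr}(h\,|\,U_r\cap V_\tau)>0$ for all $r$. These inequalities
say that $w\lambda^0$ lies in the open negative obtuse cone. Langlands's criterion
\cite[I.4.11]{MW2} now shows that $\Pi_\psi\subseteq L^2([G])$.

We turn to non-vanishing. Let $W_*\supseteq W_0$ be the stabilizer of $(\pi,\lambda^0)$, and extend
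$\sgn$ to it by $\Delta\circ u=\sgn(u)\Delta$. The operators $M(u,\lambda^0)$ define an action of
$W_*$ on $I_P(\pi,\lambda^0)$. We claim that its $\sgn$-isotypic part $I'$ is non-zero. The group
$W_*$ is generated by $W_0$ and by elements which move only the zero coordinates of $\lambda^0$.
So it suffices to prove the claim on the smaller symplectic group which carries these coordinates,
at $\lambda=0$. There all the $\pi_j$ are orthogonal. By \cite{Sh1}, the Whittaker coefficient of
the Eisenstein series is a product of Jacquet integrals, which can be made non-zero at $0$, divided
by
\[
\prod_{i<j,\,\pm}L^S(1+\lambda_i\pm\lambda_j,\pi_i\times\pi_j)
\prod_jL^S(1+\lambda_j,\pi_j)L^S(1+2\lambda_j,\pi_j,\wedge^2).
\]
Near $0$ this product is $\Delta^{-1}$ times a unit, where $\Delta$ is now formed on the smaller
group. Hence $E/\Delta$ is non-zero at $0$. By the functional equations it factors through the
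$\sgn$-isotypic part, and the claim follows.

By Lemma \ref{lem: operators}(3) there is $\varphi\in I'$ with $M_*\varphi\ne0$. Consider the
component of type $w_1\pi$ and exponent $-\lambda^0$ in the constant term of
$E^*(\varphi,\lambda^0)$ along the standard parabolic subgroup $P'$ with Levi part $w_1Mw_1^{-1}$.
It comes from the coset $w_1W_*$ and is a polynomial in $Z=w_1^{-1}H_{P'}(g)$. Compute it along a
generic line $\lambda^0+t\eta$. Its part of degree $q=\deg\Delta$ is
\[
\frac{M_*\varphi}{q!\,\Delta(\eta)}\sum_{u\in W_*}\sgn(u)\langle u\eta,Z\rangle^q.
\]
The sum is a non-zero multiple of $\Delta(\eta)\Delta(Z)$. Thus $E^*(\varphi,\lambda^0)\ne0$.
\end{proof}

\section{The main result}\label{sec: main}

\subsection{}\label{sec: pair}
Let $(G,H)=(\Sp_{2n},\Sp_n\times\Sp_n)$. We first recall the formula of \cite[Theorem 5.1]{LO}.
Let $P=MU$ be standard and $\phi\in P^R(P,\pi)$. The periods of $\theta_\phi$ vanish unless
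$M=\GL_{n_1}\times\dots\times\GL_{n_k}$. In that case
\begin{equation}\label{eq: period}
\int_{[H]}\theta_\phi=\sum_x\int J(\phi[\lambda],x,\lambda)\,d\lambda,
\end{equation}
and likewise for the translates of $\phi$. Here $x$ runs over finitely many orbits, $J$ is the
intertwining period, and $\lambda$ runs over a vertical contour in an affine subspace $\sing_x$.
By \cite[\S3.5]{LO}, each $x$ divides $\{1,\dots,k\}$ into pairs $i<j$ with $n_i=n_j$ and
singletons, and $\sing_x$ is defined by the following conditions.
\begin{enumerate}
\item[(a)] Each pair gives one equation $\lambda_i\pm\lambda_j=1$.
\item[(b)] Each singleton with $n_j$ even gives $\lambda_j=\frac12$.
\item[(c)] The other singletons have $n_j=1$ and are even in number. Their coordinates are
prescribed integers of alternating parity, the first of which is $0$.
\end{enumerate}
If there are no singletons of kind (c), then $\sing_x$ determines $x$. The form $J$ vanishes on
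$I_P(\pi)$ unless $\pi_j\in\{\pi_i,\pi_i^\vee\}$ in (a) and $\pi_j=\one$ in (c). The space
$L^2_{\disc,H\type}([G])$ is the part of the discrete spectrum whose cuspidal support is conjugate
to some $(\pi,\lambda)$ with $\lambda\in\sing_x$ and $J(\cdot,x,\cdot)\not\equiv0$ on $I_P(\pi)$.

The set $X$ consists of the involutions of trace zero in $G(F)$. An element of $X_L$ defines a
non-degenerate alternating form on each general linear block of $L$. Hence $X_L$ is empty unless
$L\simeq\GL_{2m_1}\times\dots\times\GL_{2m_l}\times\Sp_{2m}$. In that case it is a single orbit,
with stabilizer $L_H=\Sp_{m_1}\times\dots\times\Sp_{m_l}\times\Sp_m\times\Sp_m$.

\begin{lemma}\label{lem: base}
Let $\sigma_i$ be a cuspidal representation of $[\GL_{m_i}]$, $i=1,\dots,l$. Let
$\tau'_1,\dots,\tau'_t$ be distinct symplectic cuspidal representations with
$L(\frac12,\tau'_j)\ne0$, whose degrees add up to $2m$. Let $\Pi$ be the multi-residue at
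$(\frac12,\dots,\frac12)$ of the Eisenstein series on $\Sp_{2m}$ induced from
$\tau'_1\otimes\dots\otimes\tau'_t$. Then
\[
\Speh(\sigma_1,2)\otimes\dots\otimes\Speh(\sigma_l,2)\otimes\Pi\subseteq L^2_{\disc,X\dist}([L]).
\]
\end{lemma}

\begin{proof}
Each factor is distinguished, for all large $R$, by \cite[Corollary 7.7 and Theorem
8.11]{LO}.\footnote{The proof of Theorem 8.11 is reduced in \cite{LO} to a single cuspidal datum by
a Stone--Weierstrass argument on a non-unitary part of the dual. That step can be replaced by a
device from \cite{BLZZ}. Let $(M,\pi)$ be another cuspidal datum, with $M$ in the Siegel Levi
subgroup, and let $\nu\mapsto\nu_M$ be the projection to $\aaa_{M,\C}$. By \cite[Lemma 8.1]{LO}
there is an unramified Hecke operator $\mathcal T$ whose eigenvalue on $\Pi$ differs from its
eigenvalues $\hat{\mathcal T}(\lambda)$ on $I_P(\pi,\lambda)$ at the points
$\lambda=(u\chi_\Pi)_M$, $u\in W_\C$. Then
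$\prod_u(\mathcal T-\hat{\mathcal T}((u\nu)_M))$ is a polynomial in $\mathcal T$ with coefficients
in $\OO_G$. It preserves $\PP_G^\circ$ by Lemma \ref{lem: multiplier}, kills $P^R(P,\pi)$, and acts
on $\Pi$ by a non-zero scalar.}
Let $f\in\PP_L^\circ$. Integrate $f$ in all the variables but one, each time either over a
translate of the relevant subgroup or against a square-integrable form. The result is a pseudo
Eisenstein series in the last variable, with $R$ decreased by a bounded amount. We may therefore
replace the periods by inner products one factor at a time, and the total integral remains zero.
\end{proof}

\begin{remark}\label{rem: conjecture}
For our pair, Theorem \ref{thm: decomposition} is \cite[Conjecture 8.5]{LO}, with the discrete
$L_H$-distinguished spectrum defined on $L$ itself rather than factor by factor. The theorem and
its proof also hold for $R=\infty$, that is, for entire sections which decrease rapidly in every
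tube. In that case the argument just given loses nothing, and the two definitions agree.
\end{remark}

\subsection{The parameters of the distinguished spectrum}

\begin{theorem}\label{thm: main}
Let $\psi$ be a parameter satisfying \eqref{eq: nonvan}. The following are equivalent.
\begin{enumerate}
\item $L^2_{\disc,H\dist}([G])$ contains a representation with parameter $\psi$.
\item $L^2_{\disc,H\type}([G])$ contains a representation with parameter $\psi$.
\item $\psi$ satisfies \eqref{eq: balanced}.
\end{enumerate}
When they hold, $\Pi_\psi\subseteq L^2_{\disc,H\dist}([G])$.
\end{theorem}

\begin{proof}
By \eqref{eq: upper}, (1) implies (2).

Assume (2), and let $(\pi,\lambda)$, with $\lambda\in\sing_x$, represent the cuspidal support.
Let $\tau$ be orthogonal. By \cite[II, Theorem 4.4]{JS}, the eigenvalues of $h/2$ on $V_\tau$ are
the $\pm\lambda_j$ with $\pi_j=\tau$, together with an additional $0$ if $\tau=\one$. In particular
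these $\lambda_j$ are integers. By (a), (b) and (c), exactly half of them are odd. The trace of
$(-1)^{h/2}$ on $V_\tau$ is therefore $1$ if $\tau=\one$ and $0$ otherwise. This trace is the
left-hand side of \eqref{eq: balanced}, so (3) holds.

Assume (3), and use the notation of \S\ref{sec: residual}. We divide the coordinates of
$\lambda^0$ belonging to a given $\tau$ into pairs. Let $m_j$ be the multiplicity of $j$ as an
eigenvalue of $h/2$ on $V_\tau$, so that $m_j\ge m_{j+1}$ for $j\ge0$. Starting from the largest
value, form $m_{j+1}-m_{j+2}+m_{j+3}-\cdots\ge0$ pairs with values $(j+1,j)$, for each $j\ge0$.
If $\tau$ is orthogonal, the number of pairs $(1,0)$ required is
$\#\{i:\tau_i=\tau,\ a_i\equiv3\bmod4\}$. By \eqref{eq: balanced} this equals
$\lfloor m_0/2\rfloor$, the number of zero coordinates, so all the coordinates are used up. If
$\tau$ is symplectic, some coordinates equal to $\frac12$ may be left. We pair them with each
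other, leaving at most one singleton.

Each pair determines a root $\lambda_i\pm\lambda_j$ in $\Sigma_1$, and each singleton a root
$2\lambda_j$ in $\Sigma_1$. (For the pairs $(1,0)$ take the minus sign.) Let $\sing\ni\lambda^0$
be the affine subspace on which all these roots are equal to $1$. Choose a signed permutation $w$
which keeps the order and the signs of the singletons and carries $\sing$ to
\[
\{(s_1+\tfrac12,s_1-\tfrac12,\dots,s_l+\tfrac12,s_l-\tfrac12,\tfrac12,\dots,\tfrac12)\}.
\]
It does not change the sign of any coroot which is constant on $\sing$. Hence $M(w,\lambda)$ is
holomorphic at the generic points of $\sing$. The singletons carry distinct representations, so
the only elements of $\Sigma$ which are constant on $\sing$ are the chosen roots and their
negatives. Consequently, at a generic point of $\sing$, $E^*(\varphi,\lambda)$ is a scalar multiple
of the multi-residue along $\sing$ of
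\[
E(\varphi,\lambda)=E(M(w,\lambda)\varphi,w\lambda).
\]
By induction in stages, this is an Eisenstein series with parameter $(s_1,\dots,s_l)$, induced from
a representation as in Lemma \ref{lem: base}. By Proposition \ref{prop: induction},
$\int_{[G]}f\,E^*(\varphi,\lambda)=0$ for $f\in\PP_G^\circ$ and generic $\lambda\in\sing$ near
$\lambda^0$. Since $E^*$ is holomorphic there, the same is true at $\lambda^0$. Together with
Proposition \ref{prop: residual} this gives $0\ne\Pi_\psi\subseteq L^2_{\disc,H\dist}([G])$.
\end{proof}

\subsection{Strictness of the upper bound}
We need a local fact, which we obtain by the Jacquet module method of Tadi\'c \cite{Ta}. We use his
notation $\times$ and $\rtimes$ for parabolic induction. Let $\rho$ be a supercuspidal
representation of $\GL_2$ over a $p$-adic field with trivial central character, and put
$\rho_s=\rho|\det|^s$. Then $\rho_{1/2}\rtimes1$ is reducible \cite[Theorem 8.1]{Sh2}, and its
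Langlands quotient $\Pi_\rho$ has Jacquet module $\rho_{-1/2}$. On $\Sp_4$ we take Jacquet modules
with respect to $\GL_2\times\GL_2$, and abbreviate $\rho_{\pm1/2}\otimes\rho_{\pm1/2}$ to
$(\pm,\pm)$.

\begin{lemma}\label{lem: local}
The representation $\Speh(\rho,2)\rtimes1$ has an irreducible summand $\sigma^-$ whose Jacquet
module is $(-,+)$. It is not a subquotient of $\rho_{-1/2}\rtimes\Pi_\rho$.
\end{lemma}

\begin{proof}
The semisimplified Jacquet modules of the two induced representations are
\[
2(-,+)+2(-,-)\qquad\text{and}\qquad(-,+)+(+,-)+2(-,-).
\]
Both representations are subquotients of $\rho_{1/2}\times\rho_{1/2}\rtimes1$ in the Grothendieck
group, and there $(-,-)$ occurs twice. As $\rho_{-1/2}\times\rho_{-1/2}$ is irreducible, both
copies belong to one irreducible constituent $\sigma^+$, which thus occurs in both representations.
The first representation is unitary, so each of its constituents contains $(-,+)$ by Frobenius
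reciprocity. The second shows that $\sigma^+$ contains $(-,+)$ at most once. So $\sigma^+$ has
Jacquet module $(-,+)+2(-,-)$, and both assertions follow.
\end{proof}

Fix a cuspidal representation $\tau$ of $\GL_2(\A)$ with trivial central character and
$L(\frac12,\tau)\ne0$, which is supercuspidal at two finite places $v$ and $v'$. To obtain one,
start from a representation which is moreover Steinberg at a third place, and take a suitable
quadratic twist \cite[Theorem B]{FH}. Let $\mathsf E(\varphi,s)$ be the Eisenstein series on
$\Sp_4$ induced from $\Speh(\tau,2)$. It is holomorphic at $s=0$. Let $I^-$ be the subspace of the
induced space whose $v$-component is $\sigma^-_v$, and put $\sigma=\mathsf E(I^-,0)$.

\begin{lemma}\label{lem: sigma}
The space $\sigma$ is non-zero. Its constant term along the standard parabolic subgroup with Levi
part $\GL_2\times\GL_2$ embeds it in $I(\tau\otimes\tau,(-\frac12,\frac12))$.
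\end{lemma}

\begin{proof}
The Siegel constant term of $\mathsf E(\varphi,s)$ is $\varphi_s+(M(s)\varphi)_{-s}$ plus a term
whose central exponent at $s=0$ is different. Suppose that $\sigma=0$. Then $M(0)=-1$ on $I^-$, and
the map $\varphi\mapsto\partial_s\mathsf E(\varphi,0)$ is $\Sp_4(F_{v'})$-equivariant on $I^-$.
The Siegel constant term of this derivative has the logarithmic term $2\varphi\log|\det|$. Now take
$\varphi\ne0$ with $v'$-component in $\sigma^-_{v'}$. We reach a contradiction, because the center
of $\GL_4(F_{v'})$ acts by a character on the Siegel Jacquet module of $\sigma^-_{v'}$. The second
assertion follows from the description of the Jacquet module of $\sigma_v^-$.
\end{proof}

\begin{theorem}\label{thm: strict}
Let $n\ge3$ and $\psi=\tau[4]\boxplus\tau[2]\boxplus\one[4n-11]$. Then $L^2_{\disc,H\type}([G])$
contains irreducible representations with parameter $\psi$ both inside and outside
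$L^2_{\disc,H\dist}([G])$. In particular, the inclusion \eqref{eq: upper} is strict.
\end{theorem}

\begin{proof}
Theorem \ref{thm: main} provides the distinguished ones. Let $P$, $\pi$ and $\lambda^0$ be as in
\S\ref{sec: datum} and put $m=n-3$. We write $\lambda=(y;t_1,t_2,t_3)$, where the $t_j$ are the
coordinates belonging to $\tau$ and $y\in\C^{2m}$ consists of the others. Then
$\lambda^0=(y^0;\frac32,\frac12,\frac12)$ with $y^0=(2m,\dots,2,1)$. The blocks of $M$ remain in
decreasing order of $\lambda^0$, so $t_2$ and $t_3$ belong to the last two. Put
$\mu=(y^0;\frac32,\frac12,-\frac12)$.

We first construct a residual representation. Let $Q\supseteq P$ be obtained by enlarging the last
two blocks to $\Sp_4$. Consider the Eisenstein series in $(y,t_1)$ induced from $Q$, with $\sigma$
on the factor $\Sp_4$. Its cuspidal constant terms are the sums of $M(w,\lambda)\varphi_P$, where
$\lambda=(y;t_1,-\frac12,\frac12)$ and $w$ preserves the positivity of the roots of $\Sp_4$. Near
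$(y,t_1)=(y^0,\frac32)$ all the local intertwining integrals converge. The quotients of partial
$L$-functions have no zeros there, since $L(\frac12,\tau)\ne0$. Their poles are simple and lie
along
\[
y_i-y_{i+1}=1,\qquad y_{2m}=1,\qquad t_1+t_2=1,\qquad t_1-t_3=1.
\]
Multiply by the product of these $2m+2$ equations, the last two of which coincide, and evaluate at
$(y^0,\frac32)$. Call the resulting space $\Pi'$. Only the $w$ which make all the $2m+2$ roots
negative survive. The exponents of $\Pi'$ are therefore shuffles of $(-2m,\dots,-1)$ with
$(-\frac32,-\frac12,\frac12)$, and $\Pi'$ is square-integrable. The longest $w$ gives the exponent
$-\mu$. Its term is non-zero, as is seen on sections supported in the big cell at the ramified
places, and it takes values in a space induced from $\sigma$. Finally,
$\Pi'\subseteq L^2_{\disc,H\type}([G])$, since $\Pi'$ has the same cuspidal support as $\Pi_\psi$.

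It remains to find $\theta_\phi\in\PP_G^\circ$ which is not orthogonal to $\Pi'$. By (a), (b) and
(c) there is exactly one $x$ in \eqref{eq: period} with $\mu\in\sing_x$. Its equations are
\[
y_{2i-1}-y_{2i}=1\ \ (1\le i\le m),\qquad t_1+t_3=1,\qquad t_2=\tfrac12.
\]
Let $w$ be the transposition of the last two blocks. By \cite[Corollary 4.12]{LO} we have
$J(\varphi,x,\lambda)=J(M(w,\lambda)\varphi,x',w\lambda)$, where the last block is a singleton for
$x'$. The integral defining the right-hand side contains, as an inner integral, the closed orbit
integral over $\Sp_1\times\Sp_1$ on the representation $\tau|\det|^{1/2}\rtimes1$ of $\Sp_2(\A)$.
By \cite[Theorem 2]{GRS1} this inner integral is the period of the residue of the Eisenstein
series. At $v$ it thus factors through $\Pi_\rho$, where $\rho=\tau_v$. Hence $J(\cdot,x,\lambda)$
vanishes on the vectors whose $v$-component is induced from the kernel of the composite
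\[
A(t_3):\rho_{1/2}\times\rho_{t_3}\rtimes1\longrightarrow\rho_{t_3}\times\rho_{1/2}\rtimes1
\longrightarrow\rho_{t_3}\rtimes\Pi_\rho.
\]

The operator $A(t)$ is rational in $q_v^{-t}$ and is surjective for generic $t$. On the vectors
fixed by any open compact subgroup, its generic kernel extends to an algebraic subbundle over
$\C^*$. Let $\mathcal K$ be the union of the fibers of these bundles at $t=-\frac12$. It is a
subrepresentation of $I_0=\rho_{1/2}\times\rho_{-1/2}\rtimes1$. By continuity of characters,
$I_0/\mathcal K$ has the same composition factors as $\rho_{-1/2}\rtimes\Pi_\rho$. By
Lemma \ref{lem: local}, every surjection $I_0\to\sigma^-_v$ remains surjective on $\mathcal K$.
Consequently there is a vector $\varphi_v\otimes\varphi^v\in I_P(\pi,\mu)$, with $\varphi_v$
induced from $\mathcal K$, whose pairing with the term of exponent $-\mu$ of some $\varphi'\in\Pi'$
is non-zero. Extend $\varphi_v$ to a Laurent polynomial $\varphi_v(t)$ in $q_v^{-t}$ with values in
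the space induced from the subbundle, and put
\[
\phi[\lambda]=p(\lambda)e^{\langle\lambda,\lambda\rangle}\varphi_v(t_3)\otimes\varphi^v.
\]
Here $p$ is a polynomial with $p(\mu)\ne0$ which vanishes on all the other subspaces in
\eqref{eq: period} and at all the other conjugates of $\mu$. Every term of \eqref{eq: period}
vanishes for every translate of $\phi$, so $\theta_\phi\in\PP_G^\circ$. On the other hand,
$(\theta_\phi,\varphi')$ is the pairing of $\phi[\mu]$ with the term of exponent $-\mu$ of
$\varphi'$, which is non-zero. Thus some irreducible summand of $\Pi'$ is not contained in
$L^2_{\disc,H\dist}([G])$.
\end{proof}

\begin{remark}\label{rem: open}
By Theorem \ref{thm: strict}, no condition on the parameter alone can describe
$L^2_{\disc,H\dist}([G])$, even inside $L^2_{\disc,H\type}([G])$. We have not determined which
representations with parameter $\psi$, other than those in $\Pi_\psi$, are distinguished. Nor have
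we treated the parameters for which \eqref{eq: nonvan} fails; for them our proof shows only that
\eqref{eq: balanced} is necessary.
\end{remark}

\end{document}
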